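\documentclass{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}

\def\ma{\mathcal{A}}
\def\mb{\mathcal{B}}
\def\mf{\mathcal{F}}
\def\mh{\mathcal{H}}
\def\ml{\mathcal{L}}
\def\mn{\mathcal{N}}
\def\mx{\mathcal{X}}
\def\my{\mathcal{Y}}
\newcommand{\dist}{{\rm dist}\hskip0.02cm}
\newcommand{\lin}{{\rm lin}\hskip0.02cm}
\newcommand{\ep}{\varepsilon}
\newcommand{\WOT}{{\rm WOT}}

\begin{document}
\title{Multiple transitivity, weak operator topology and ultra-weak density of operator algebras via theta functions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract:} An operator algebra is $n$-transitive if its elements approximate every operator on every $n$-dimensional subspace. For each $n$ we construct an algebra on a Hilbert space which is $n$-transitive but not $(n+1)$-transitive. In particular, $2$-transitivity does not imply density in the weak operator topology. We also construct a proper ultra-weakly closed algebra which is dense in the weak operator topology. More precisely, for each infinite-dimensional compact $K$ there is an algebra which approximates all operators uniformly on every compact with sufficiently small Kolmogorov widths, but fails to do so on $K$.

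\section{Introduction}

Let $\ma$ be a linear space of operators on a Banach space $\mx$, and let $K\subset\mx$ be a compact. We call $\ma$ {\it dense on $K$} if it is dense in $\ml(\mx)$ with respect to the seminorm $\|T\|_K=\sup_{x\in K}\|Tx\|$. If this holds for all compacts of dimension at most $n$, then $\ma$ is called {\it $n$-transitive}. A unital algebra is $1$-transitive, or {\it transitive}, exactly when it has no nontrivial closed invariant subspaces. Density in the weak operator topology (\WOT) means density on all finite-dimensional compacts, and ultra-weak density means density on all compacts. So we have a chain of conditions
\begin{equation}\label{E:chain}
\text{transitive}\Leftarrow 2\text{-transitive}\Leftarrow\dots\Leftarrow \text{\WOT-dense}\Leftarrow\text{ultra-weakly dense}.
\end{equation}
For selfadjoint algebras on a complex Hilbert space all these conditions coincide. If approximation is replaced by exact interpolation, then, by Jacobson's density theorem, a $2$-transitive algebra is $n$-transitive for every $n$. The question behind this paper is: ``On how large a set must one test an algebra to be sure that it is dense?''. We prove that {\it none of the implications in \eqref{E:chain} can be reversed for algebras of operators on a Hilbert space}.

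In Section 2 we define an explicit family of algebras depending on two numbers $\alpha,\beta>0$. The results of Sections 2--3 show that the degree of transitivity of these algebras is governed by the least denominator of a fraction lying between $\alpha$ and $1-\beta$, so that every finite degree occurs (Theorem \ref{T:main}). In Section 4 we separate the last two conditions in \eqref{E:chain}, and show that between them there is a further infinite scale, measured by Kolmogorov widths (Theorem \ref{T:widths}). Section 5 contains consequences for invariant operator ranges and for pairs of operators.
\medskip

\noindent{\bf Notation.} Scalars may be real or complex. By $\ml(\mx)$ we denote the algebra of bounded operators on $\mx$, by $\lin(K)$ the linear span of $K$, and by
\[d_n(K)=\inf_{\dim V=n}\ \sup_{x\in K}\dist(x,V)\]
its Kolmogorov $n$-width. The {\it ultra-weak topology} on $\ml(\mx)$ is generated by the functionals
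\begin{equation}\label{E:rho}
\rho(T)=\sum_\nu\langle Tf_\nu,g_\nu\rangle,\qquad f_\nu\in\mx,\quad g_\nu\in\mx^*,\quad \sum_\nu\|f_\nu\|\,\|g_\nu\|<\infty.
\end{equation}
These are exactly the functionals continuous for uniform convergence on compacts \cite[Proposition 1.e.3]{LT77}. The {\it rank} of $\rho$ is the least possible number of terms in \eqref{E:rho}. By the Hahn--Banach theorem, $\ma$ is $n$-transitive if and only if no nonzero functional of rank at most $n$ vanishes on it.
\medskip

\noindent{\bf Remark on related work.} We were led to the subject by the paper of Ostrovskii and Shulman \cite{OS09}. They use Kolmogorov widths to describe \WOT-closures of sets of operators which cover a compact or an operator range, and they need a separate argument to obtain ultra-weak density \cite[Section 4.3]{OS09}. Theorem \ref{T:widths} shows that the latter step is not automatic even for algebras.

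On a complex Hilbert space a transitive algebra is \WOT-dense if it contains a maximal abelian von Neumann algebra \cite{Arv67}, an abelian von Neumann algebra of finite multiplicity \cite{DP72}, or a nonzero compact operator \cite{Lom73}. The same is true if it has no nontrivial invariant operator ranges \cite{Foi72}; see also \cite{NRRR79}. The question whether $2$-transitivity implies density goes back to Arveson \cite{Arv67}. The answer is positive for algebras containing the commutant of a finite von Neumann algebra \cite{FHR07}. For representations on Banach spaces see \cite{Dix97}.

Transitive algebras which are not dense were found on Banach spaces by Enflo \cite{Enf87} and Read \cite{Rea85}, and on a Hilbert space in the recent preprint \cite{Ope26} (see also \cite[Section 9.4.3]{Xie26}). Each of them commutes with a non-scalar operator and therefore is not $2$-transitive. So these works settle the first implication in \eqref{E:chain}. As far as we know, no algebra separating any of the remaining conditions was known on a Hilbert space, and no non-dense $2$-transitive algebra was known on any Banach space. For intransitive algebras the two closures were known to differ \cite{Wog87}.

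The idea of taking a measurable family of weighted shifts, together with operators which move between the fibres, comes from \cite{Ope26}. The shape of our weights and the selection of a dominating term in a convolution go back to Domar \cite{Dom81}. No results of these two papers are used below. The relations between $q$-difference equations, Gaussian decay of coefficients and vector bundles on elliptic curves are classical, see \cite{Ati57,Ram92}.
\medskip

Before turning to algebras, we note that for linear spaces the problem is trivial (cf.\ \cite{Azo86}).

\begin{example} If $\rho$ has rank $N$, $1\le N\le\infty$, then $\ker\rho$ is a proper ultra-weakly closed subspace, and it is $n$-transitive exactly when $n<N$.
\end{example}

\begin{proof} Only multiples of $\rho$ vanish on $\ker\rho$.
\end{proof}

In contrast, if $\rho$ vanishes on an algebra $\ma$, then so do all functionals $T\mapsto\rho(ATB)$ with $A,B\in\ma$, their sums and their limits. One has to make sure that the rank never drops in this process.

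\section{$n$-transitivity does not imply $(n+1)$-transitivity}

\begin{theorem}\label{T:main} Let $\mx$ be a separable infinite-dimensional Hilbert space or, more generally, $L_p[0,1]$ with $1\le p<\infty$. For each $n\in\mathbb{N}$ there is a unital \WOT-closed subalgebra of $\ml(\mx)$ which is $n$-transitive but not $(n+1)$-transitive.
\end{theorem}

In this section we construct the algebras and reduce the theorem to a statement about matrices, which is proved in Section 3.

\subsection{Weights}

Fix $\alpha,\beta>0$ and numbers $c_k>0$ with $\sum_{k\ge1}c_k\le\min(\alpha,\beta)$. For $t\in\mathbb{R}$ let
\[\gamma_k(t)=\int_0^{|t|}\min(c_ks,2^k)\,ds,\qquad \gamma=\sum_k\gamma_k,\qquad \Gamma=\sum_k2^{-k}\gamma_k.\]
We have $0\le\gamma_k(t)\le c_kt^2/2$, and $\gamma_k(t)/|t|\to2^k$ as $|t|\to\infty$. Hence
\begin{equation}\label{E:Gamma}
\Gamma(t)/|t|\to\infty\quad\text{as }|t|\to\infty.
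\end{equation}
For $\xi$ in the Hilbert cube $Q=[0,1]^{\mathbb{N}}$ put
\[\psi_\xi(t)=\begin{cases}\ \ \alpha t^2/2-\sum_k\xi_k\gamma_k(t),&t\ge0,\\ -\beta t^2/2+\sum_k(1-\xi_k)\gamma_k(t),&t\le0.\end{cases}\]
For each $t$ this is a continuous affine function of $\xi$, and on the whole line
\begin{equation}\label{E:diff}
\psi_{\xi'}-\psi_\xi=\sum_k(\xi_k-\xi'_k)\gamma_k.
\end{equation}
The derivative $\psi_\xi'$ is a Lipschitz function. Almost everywhere $\gamma_k''(t)$ equals $c_k$ for $|t|<2^k/c_k$ and $0$ otherwise. Together with the bound on $\sum c_k$ this gives
\begin{equation}\label{E:shape}
\psi_\xi''\text{ is non-decreasing on }\mathbb{R},\qquad \psi_\xi''(-\infty)=-\beta,\qquad\psi_\xi''(+\infty)=\alpha.
\end{equation}
Since $\psi_\xi(0)=\psi_\xi'(0)=0$, it follows that
\begin{equation}\label{E:bounds}
-\beta t^2/2\le\psi_\xi(t)\le\alpha t^2/2,\qquad |\psi_\xi(t)-\psi_\xi(t-m)|\le C_m(1+|t|),
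\end{equation}
where $C_m$ does not depend on $\xi$ and $t$.

Let $\Omega=[0,1)^{\mathbb{N}}\subset Q$. With coordinatewise addition modulo $1$ it is an infinite-dimensional torus, and we equip it with the corresponding compact topology and the Haar probability measure. Let $P$ be the set of those $\eta\in\Omega$ for which $\eta_k=2^{-k}$ for all but finitely many $k$. This set is dense in $\Omega$.

\begin{lemma}\label{L:nest} Let $\eta\in P$. For almost every $\omega\in\Omega$ there is $C<\infty$ such that $\psi_{\omega-\eta}-\psi_\omega\ge\frac12\Gamma-C$ on $\mathbb{R}$.
\end{lemma}

\begin{proof} By the Borel--Cantelli lemma, for almost every $\omega$ we have $\omega_k\ge2^{-k}$ for all large $k$. Then $\omega_k-(\omega-\eta)_k=2^{-k}$ for all large $k$. By \eqref{E:diff}, the function $\psi_{\omega-\eta}-\psi_\omega-\Gamma$ is a finite linear combination of the $\gamma_k$, so it is $O(|t|)$. It remains to use \eqref{E:Gamma}.
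\end{proof}

\begin{remark} {\rm Let $\mh_\omega$ be the Hilbert space of sequences $x$ with $xe^{\psi_\omega}\in\ell_2(\mathbb{Z})$. By the lemma, the unit ball of $\mh_{\omega-\eta}$ is a compact ellipsoid in $\mh_\omega$, and its widths decay faster than any geometric progression. In particular they are lacunary in the sense of \cite{OS09}. This happens although the shift $\omega\mapsto\omega-\eta$ preserves a probability measure.}
\end{remark}

\subsection{The algebra}

Fix $1\le p<\infty$ and let $p'$ be the conjugate exponent. From now on $\mx$ is the space of measurable functions $f$ on $\Omega\times\mathbb{Z}$ with the finite norm
\[\|f\|=\Big(\int_\Omega\sum_{i\in\mathbb{Z}}\big|f(\omega,i)e^{\psi_\omega(i)}\big|^p\,d\omega\Big)^{1/p}.\]
It is isometric to $L_p[0,1]$. We use the bilinear pairing
\[\langle f,g\rangle=\int_\Omega\sum_if(\omega,i)g(\omega,-i)\,d\omega,\]
also when $p=2$. Thus the norm of $g$ in $\mx^*$ is the $L_{p'}$-norm of the function $g(\omega,j)e^{-\psi_\omega(-j)}$.

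By a {\it monomial} we mean a transformation of the form
\begin{equation}\label{E:mon}
(Tf)(\omega,i)=u(\omega)\,e^{l(i+m)}f(\omega-\eta,i+m),
\end{equation}
where $u\in L_\infty(\Omega)$, $\eta\in\Omega$ and $l,m\in\mathbb{Z}$. The identity is a monomial, and so is a product of monomials. Therefore the linear span $\ma$ of those monomials which are bounded on $\mx$ is a unital algebra. For a bounded monomial we have
\begin{equation}\label{E:pair}
\langle Tf,g\rangle=\int_\Omega u(\omega)\sum_{i+j=m}e^{li}f(\omega-\eta,i)\,g(\omega,j)\,d\omega.
\end{equation}

\begin{definition} {\rm A matrix $\Phi=(\Phi(i,j))_{i,j\in\mathbb{Z}}$ is called {\it null} if
\[\sum_{i+j=m}\Phi(i,j)e^{li}=0\quad\text{for all }l,m\in\mathbb{Z},\]
all the series being absolutely convergent.}
\end{definition}

The transpose of a null matrix is null. Null matrices of finite rank are provided by theta series.

\begin{lemma}\label{L:theta} If $\alpha<r/N<1-\beta$ for some $r,N\in\mathbb{N}$, then a functional of rank $N$ vanishes on $\ma$.
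\end{lemma}

\begin{proof} Let $\theta=r/N$. For $\nu=1,\dots,N$ put
\[x_\nu(i)=(-1)^ie^{i/2-\theta i^2/2}\ \text{ if }i\equiv\nu,\qquad y_\nu(j)=e^{-(1-\theta)j^2/2}\ \text{ if }j\equiv-\nu,\]
where the congruences are modulo $N$, and let all other terms be $0$. Consider $\Phi(i,j)=\sum_\nu x_\nu(i)y_\nu(j)$ on a line $i+j=m$. It vanishes there unless $N$ divides $m$. If $N$ divides $m$, then $k=(1-\theta)m+l$ is an integer and, up to a factor independent of $i$,
\[\Phi(i,m-i)e^{li}=(-1)^i\exp\Big(-\frac12\Big(i-k-\frac12\Big)^2\Big).\]
The substitution $i\mapsto2k+1-i$ changes the sign of this expression. So $\Phi$ is null.

Let $f_\nu(\omega,i)=x_\nu(i)$ and $g_\nu(\omega,j)=y_\nu(j)$. Since $\theta>\alpha$ and $1-\theta>\beta$, we get from \eqref{E:bounds} that $f_\nu\in\mx$ and $g_\nu\in\mx^*$. Both families are linearly independent. By \eqref{E:pair}, $\sum_\nu\langle Tf_\nu,g_\nu\rangle=0$ for every bounded monomial $T$.
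\end{proof}

\subsection{Reduction to matrices}

Denote by $\mn$ the set of matrices $a$ which satisfy
\begin{equation}\label{E:decay}
|a(i,j)|\le Ce^{-(\Gamma(i)+\Gamma(j))/4}
\end{equation}
for some $C<\infty$, and for which
\begin{equation}\label{E:null}
\Phi(i,j)=a(i,j)e^{-\psi_\xi(i)+\psi_\xi(-j)}\ \text{ is null for some }\xi\in Q.
\end{equation}

\begin{lemma}\label{L:local} Suppose that a nonzero functional \eqref{E:rho} vanishes on $\ma$. Let $\lambda_\nu\ge1$ be such that $\sum_\nu\lambda_\nu\|f_\nu\|\,\|g_\nu\|<\infty$. Then $\mn$ contains a nonzero matrix of the form
\[a(i,j)=\sum_\nu x_\nu(i)y_\nu(j),\qquad\sum_\nu\lambda_\nu\|x_\nu\|_\infty\|y_\nu\|_\infty<\infty,\]
where $\nu$ runs over the same (finite or infinite) set as in \eqref{E:rho}.
\end{lemma}

\begin{proof} Let $\hat f_\nu(\omega)$ be the $\ell_p$-norm of the sequence $f_\nu(\omega,i)e^{\psi_\omega(i)}$, and let $\hat g_\nu(\omega)$ be the $\ell_{p'}$-norm of $g_\nu(\omega,j)e^{-\psi_\omega(-j)}$. By H\"older's inequality, for each $\eta$ the function
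\[S_\eta(\omega)=\sum_\nu\lambda_\nu\hat f_\nu(\omega-\eta)\,\hat g_\nu(\omega)\]
is integrable. So for almost every $\omega$ we can define
\[\Phi_{\eta,\omega}(i,j)=\sum_\nu f_\nu(\omega-\eta,i)\,g_\nu(\omega,j).\]

First we choose $\eta$. For fixed $i,j$ the functions $\psi_\omega(i)$ and $\psi_\omega(-j)$ are bounded in $\omega$. Since translation is continuous in $L_p(\Omega)$, the map $\eta\mapsto\Phi_{\eta,\cdot}(i,j)\in L_1(\Omega)$ is the sum of a uniformly convergent series of continuous maps. Assume that all these maps vanish on $P$. Then they vanish on $\Omega$, and by Fubini's theorem $\sum_\nu f_\nu(\omega',i)g_\nu(\omega,j)=0$ almost everywhere. Thus the nuclear operator $h\mapsto\sum_\nu\langle h,g_\nu\rangle f_\nu$ is zero. As $\mx$ has the approximation property, $\rho=0$, a contradiction. Hence we can fix $\eta\in P$ such that $\Phi_{\eta,\omega}\ne0$ on a set of $\omega$ of positive measure.

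Next we show that $\Phi_{\eta,\omega}$ is null for almost every $\omega$. Fix $l,m\in\mathbb{Z}$. By Lemma \ref{L:nest}, \eqref{E:Gamma} and \eqref{E:bounds}, the measurable function
\[D(\omega)=\sup_i\exp\big(li+\psi_\omega(i-m)-\psi_{\omega-\eta}(i)\big)\]
is finite almost everywhere. If $u$ and $uD$ are bounded, then the monomial \eqref{E:mon} is bounded, so by \eqref{E:pair}
\[0=\rho(T)=\int_\Omega u(\omega)\sum_{i+j=m}\Phi_{\eta,\omega}(i,j)e^{li}\,d\omega.\]
The change of the order of summation and integration is justified by the majorant $|u|DS_\eta$. Since $u$ is an arbitrary bounded function on each of the sets $\{D\le R\}$, the inner sum vanishes almost everywhere. There are only countably many pairs $(l,m)$, so the claim follows.

Now fix $\omega$ for which $\Phi_{\eta,\omega}$ is nonzero and null, $S_\eta(\omega)<\infty$, and the conclusion of Lemma \ref{L:nest} holds. Let $\xi\in Q$ be the midpoint of the segment in $Q$ joining the points $\omega-\eta$ and $\omega$. Put
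\[x_\nu(i)=f_\nu(\omega-\eta,i)e^{\psi_\xi(i)},\qquad y_\nu(j)=g_\nu(\omega,j)e^{-\psi_\xi(-j)}.\]
Since $\psi_\xi=\frac12(\psi_{\omega-\eta}+\psi_\omega)$, there is $C$ such that
\[|x_\nu(i)|\le C\hat f_\nu(\omega-\eta)e^{-\Gamma(i)/4},\qquad|y_\nu(j)|\le C\hat g_\nu(\omega)e^{-\Gamma(j)/4}.\]
The matrix $\sum_\nu x_\nu(i)y_\nu(j)$ has all the required properties.
\end{proof}

\section{Estimates of the rank of null matrices from below}

\begin{theorem}\label{T:rank} If $\mn$ contains a nonzero matrix of rank at most $n$, then there are integers $r$ and $1\le N\le n$ such that $\alpha\le r/N\le1-\beta$.
\end{theorem}

The matrices \eqref{E:null} may grow very fast in some directions, so their generating series may diverge everywhere. We begin with matrices which decay in all directions, and then reach this case by a passage to the limit.

\subsection{Matrices with Gaussian decay}

We need the following form of the Riemann--Roch theorem and Serre duality (see \cite{Ati57,Gun67}). If $E$ is a holomorphic vector bundle of rank $r$ on a compact Riemann surface of genus one, then
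\begin{equation}\label{E:RR}
\dim H^0(E^*)-\dim H^0(E)=\deg\Lambda^rE^*.
\end{equation}
Here $H^0$ is the space of holomorphic sections. A nonzero holomorphic section of a line bundle of degree $d$ has exactly $d$ zeros, counted with multiplicity.

\begin{lemma}\label{L:gauss} Let $\Psi$ be a null matrix of rank $N$, $1\le N<\infty$, such that
\[|\Psi(i,j)|\le\exp\big(-\alpha i^2/2-\beta j^2/2+C(1+|i|+|j|)\big).\]
Then $\alpha\le r/N\le1-\beta$ for some integer $r$.
\end{lemma}

\begin{proof} Write $\Psi(i,j)=\sum_{\nu=1}^Nx_\nu(i)y_\nu(j)$. The $x_\nu$ form a basis of the span of the columns of $\Psi$, and the $y_\nu$ form a basis of the span of its rows. Therefore the series
\[F_\nu(z)=\sum_ix_\nu(i)z^i,\qquad G_\nu(z)=\sum_jy_\nu(j)z^j\]
define holomorphic maps $F,G:\mathbb{C}\setminus\{0\}\to\mathbb{C}^N$, each with linearly independent coordinates. For $|z|=e^t$ and $t\to+\infty$ we have
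\begin{equation}\label{E:growth}
\log\|F(z)\|\le\frac{t^2}{2\alpha}+O(t),\qquad\log\|G(z)\|\le\frac{t^2}{2\beta}+O(t).
\end{equation}
Let $v\cdot w=\sum v_\nu w_\nu$. Since $\Psi$ is null, all Laurent coefficients of $F(e^lz)\cdot G(z)$ vanish. Hence the spaces
\[V_z=\lin\{F(e^lz):l\in\mathbb{Z}\},\qquad V'_z=\lin\{G(e^lz):l\in\mathbb{Z}\}\]
annihilate each other. Let $r=\max_z\dim V_z$ and $r'=\max_z\dim V'_z$. Both maxima are attained outside a discrete set, so $r+r'\le N$. It suffices to prove that $r\ge\alpha N$, because then $r'\ge\beta N$ by symmetry.

Choose $l_1,\dots,l_r$ so that
\[W(z)=F(e^{l_1}z)\wedge\dots\wedge F(e^{l_r}z)\]
is not identically zero. Where $W(z)\ne0$, it is the Pl\"ucker vector of $V_z$. Near a zero $z_0$ we can divide $W$ by a power of $z-z_0$. So there is a holomorphic map $z\mapsto E_z$ of $\mathbb{C}\setminus\{0\}$ into the Grassmannian of $r$-dimensional subspaces of $\mathbb{C}^N$ such that $E_z=V_z$ outside a discrete set. By continuity, for all $z$,
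\[E_{ez}=E_z,\qquad F(z)\in E_z,\qquad W(z)\in\Lambda^rE_z,\qquad E_z\cdot G(z)=0.\]
Thus the spaces $E_z$ form a subbundle $E$ of the trivial bundle of rank $N$ over the torus $(\mathbb{C}\setminus\{0\})/e^{\mathbb{Z}}$.

A holomorphic section of $E$ is a holomorphic map of the torus into $\mathbb{C}^N$, hence a constant vector $v$. It satisfies $v\cdot G(z)\equiv0$, so $v=0$. Thus $H^0(E)=0$. On the other hand, the $N$ coordinate functionals define sections of $E^*$. These are linearly independent, because $F(z)\in E_z$ and the $F_\nu$ are linearly independent. By \eqref{E:RR}, $\deg\Lambda^rE^*\ge N$.

Let $\varphi$ be a linear functional on $\Lambda^r\mathbb{C}^N$ such that $\varphi\circ W\not\equiv0$. It defines a nonzero section of $\Lambda^rE^*$, which has at least $N$ zeros on the torus. Hence the holomorphic function $\varphi\circ W$ has at least $N$ zeros, with multiplicity, in each annulus $e^t\le|z|<e^{t+1}$.

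Let $J(t)$ be the mean value of $\log|\varphi\circ W|$ on the circle $|z|=e^t$. By Jensen's formula $J$ is piecewise linear, and its slope jumps at $t$ by the number of zeros on this circle. So $J(t)\ge Nt^2/2-O(t)$. But \eqref{E:growth} gives $J(t)\le rt^2/(2\alpha)+O(t)$. Therefore $r\ge\alpha N$.
\end{proof}

\subsection{The maximal term}

The following observation will justify the passage to the limit.

\begin{lemma}\label{L:convex} Let convex functions $\chi_L$ on $\mathbb{R}$ converge pointwise to a finite function $\chi$ such that $\chi(t)\to+\infty$ as $|t|\to\infty$. If $|v_L(i)|\le1$ and $v_L(i)\to v(i)$ for all $i\in\mathbb{Z}$, then $\sum_iv_L(i)e^{-\chi_L(i)}\to\sum_iv(i)e^{-\chi(i)}$.
\end{lemma}

\begin{proof} Choose $t_0>0$ with $\chi(\pm t_0)>\chi(0)+1$. For large $L$ the same holds for $\chi_L$, and by convexity $\chi_L(t)\ge\chi_L(0)+|t|/t_0$ for $|t|\ge t_0$. Apply dominated convergence.
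\end{proof}

\begin{proof}[Proof of Theorem \ref{T:rank}] Let $a\in\mn$ be nonzero and of rank at most $n$, and let $\Phi$ and $\xi$ be as in \eqref{E:null}. Write $\psi=\psi_\xi$ and $\widetilde\psi(t)=-\psi(-t)$. Then
\[\Phi(i,j)=a(i,j)e^{-\psi(i)-\widetilde\psi(j)},\]
and $\widetilde\psi$ satisfies \eqref{E:shape} with $\alpha$ and $\beta$ interchanged. We use no other properties of $\psi$ and $\widetilde\psi$, so rows and columns play symmetric roles.
\medskip

\noindent{\bf 1.} By \eqref{E:Gamma} and \eqref{E:decay}, for each $L\in\mathbb{N}$ the expression $|a(i,j)|e^{L(i+j)}$ attains its maximum $M_L>0$ at some point $(i_L,j_L)$.

Call $i$ {\it exceptional} if the row $a(i,\cdot)$ is not a finite linear combination of rows with larger numbers. The exceptional rows are linearly independent, so there are at most $n$ of them. For every other $i$ there is $A_i<\infty$ such that
\begin{equation}\label{E:rows}
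\sup_j|a(i,j)|e^{L(i+j)}\le A_ie^{-L}M_L\quad\text{for all }L.
\end{equation}
Fix finitely many rows which form a basis of the span of all rows, and let $i_0$ be the least of their numbers. Since $a$ is bounded, the coefficients of all rows in this basis are uniformly bounded. So for $i<i_0$ the constant in \eqref{E:rows} can be taken independent of $i$. Hence $i_L\ge i_0$ for large $L$. In the same way $j_L$ is bounded from below.
\medskip

\noindent{\bf 2.} Put
\[b_L(i,j)=\frac{a(i_L+i,j_L+j)}{a(i_L,j_L)}\,e^{L(i+j)}.\]
Then $|b_L|\le1$, $b_L(0,0)=1$, and $b_L$ has rank at most $n$. Let
\[R_L(i,j)=\big[\psi(i_L+i)-\psi(i_L)-\psi'(i_L)i\big]+\big[\widetilde\psi(j_L+j)-\widetilde\psi(j_L)-\widetilde\psi'(j_L)j\big],\]
and let $s_L$ be the fractional part of $\psi'(i_L)-\widetilde\psi'(j_L)$. Cancel the factors which are constant on a line $i+j=m$, and shift $l$ by an integer. The condition that $\Phi$ is null becomes
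\begin{equation}\label{E:rescaled}
\sum_{i+j=m}b_L(i,j)\exp\big(-R_L(i,j)+(l-s_L)i\big)=0,\qquad l,m\in\mathbb{Z}.
\end{equation}
The second derivative of $t\mapsto R_L(t,m-t)$ is $\psi''(i_L+t)-\psi''(t-j_L-m)$ almost everywhere. By \eqref{E:shape},
\begin{equation}\label{E:conv}
t\mapsto R_L(t,m-t)\ \text{ is convex if }\ i_L+j_L+m\ge0.
\end{equation}

Pass to a subsequence along which $b_L\to b$ pointwise, $s_L\to s\in[0,1]$, and each of the sequences $i_L$, $j_L$ is constant or tends to $+\infty$. Then $|b|\le1$, $b(0,0)=1$, and $b$ has rank at most $n$, since all its minors of order $n+1$ vanish.
\medskip

\noindent{\bf 3.} We show that $i_L$ cannot be constant. Assume that $i_L=i_*$. By \eqref{E:rows}, $b$ has at most $n$ nonzero rows. We claim that there are numbers $w_i>0$ such that
\begin{equation}\label{E:finite}
\sum_ib(i,-i)\,w_i\,e^{li}=0\quad\text{for all integers }l\ge2.
\end{equation}
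If $j_L$ is constant too, this is \eqref{E:rescaled} with $m=0$, which in this case does not depend on $L$. If $j_L\to+\infty$, then $R_L(t,-t)$ tends to
\[R(t)=\psi(i_*+t)-\psi(i_*)-\psi'(i_*)t+\beta t^2/2.\]
By \eqref{E:shape}, $R\ge0$ and $R(t)/t\to\infty$ as $t\to+\infty$. So for $l\ge2$ the function $R(t)-(l-s)t$ tends to $+\infty$ at both ends of the line. Now \eqref{E:finite} follows from \eqref{E:rescaled}, \eqref{E:conv} and Lemma \ref{L:convex}.

The sum in \eqref{E:finite} has only finitely many nonzero terms, and the term with $i=0$ is one of them. As $l\to\infty$, the last nonzero term dominates the others. This is a contradiction.
\medskip

\noindent{\bf 4.} Thus $i_L\to+\infty$ and, by symmetry, $j_L\to+\infty$. By \eqref{E:shape}, $R_L(i,j)\to\alpha i^2/2+\beta j^2/2$. In view of \eqref{E:conv}, Lemma \ref{L:convex} allows us to pass to the limit in \eqref{E:rescaled} for all $l$ and $m$. We conclude that the matrix
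\[\Psi(i,j)=b(i,j)\exp\big(-\alpha i^2/2-\beta j^2/2-si\big)\]
is null. Its rank is between $1$ and $n$, and Lemma \ref{L:gauss} completes the proof.
\end{proof}

Lemma \ref{L:local} (with $\lambda_\nu=1$) and Theorem \ref{T:rank} yield

\begin{corollary}\label{C:trans} If no fraction $r/N$ with $1\le N\le n$ satisfies $\alpha\le r/N\le1-\beta$, then $\ma$ is $n$-transitive. In particular, $\ma$ is \WOT-dense if $\alpha+\beta>1$.
\end{corollary}

\begin{proof}[Proof of Theorem \ref{T:main}] Take $\alpha=\frac1{n+2}$ and $\beta=\frac{2n-1}{2n+1}$. Then
\[0<\alpha<\frac1{n+1}<1-\beta<\frac1n.\]
By Corollary \ref{C:trans}, the \WOT-closure of $\ma$ is $n$-transitive. By Lemma \ref{L:theta}, a functional of rank $n+1$ vanishes on it.
\end{proof}

\section{Ultra-weak topology and Kolmogorov $n$-widths}

\begin{theorem}\label{T:widths} Let $K$ be an infinite-dimensional compact in a separable Hilbert space $\mh$. There exist a unital ultra-weakly closed algebra $\mb\subset\ml(\mh)$ and numbers $\ep_n>0$ such that
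\begin{itemize}
\item[{\bf (A)}] $\mb$ is dense on every compact $K'$ with $d_n(K')=O(\ep_n)$. In particular, $\mb$ is \WOT-dense in $\ml(\mh)$.
\item[{\bf (B)}] $\mb$ is not dense on $K$. In particular, $\mb\ne\ml(\mh)$.
\end{itemize}
\end{theorem}

Throughout this section $\alpha=\beta=1$. The two lemmas below hold for all $p$.

\begin{lemma}\label{L:delta} For each choice of $\{c_k\}$ there is a non-increasing sequence $\delta_n\in(0,1]$ with the following property: if a functional \eqref{E:rho} vanishes on $\ma$ and $\sum_\nu\|f_\nu\|\,\|g_\nu\|/\delta_\nu<\infty$, then it is zero.
\end{lemma}

\begin{proof} Let $\mn_n$ be the set of those $a\in\mn$ which satisfy \eqref{E:decay} with $C=n$ and have $\|a\|_\infty=1$. This set is compact in $\ell_\infty(\mathbb{Z}^2)$. Indeed, each sequence in $\mn_n$ has a subsequence along which the matrices converge pointwise and the corresponding points $\xi$ converge in $Q$. By \eqref{E:decay} the matrices converge uniformly. Condition \eqref{E:null} passes to the limit by dominated convergence, in view of \eqref{E:Gamma}, \eqref{E:bounds} and \eqref{E:decay}.

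The set $\mf_n$ of bounded matrices of rank at most $n$ is closed, and by Theorem \ref{T:rank} it does not meet $\mn_n$. Hence
\[\delta_n=\min\{1,\dist(\mn_n,\mf_n)\}>0\]
(we take $\delta_n=1$ if $\mn_n$ is empty). These numbers do not increase. Every nonzero $a\in\mn$ satisfies $a/\|a\|_\infty\in\mn_n$ for large $n$, and then
\begin{equation}\label{E:far}
\dist(a,\mf_n)\ge\delta_n\|a\|_\infty.
\end{equation}

If a functional as in the statement were nonzero, Lemma \ref{L:local} with $\lambda_\nu=1/\delta_\nu$ would give a nonzero $a\in\mn$ with
\[\dist(a,\mf_n)\le\sum_{\nu>n}\|x_\nu\|_\infty\|y_\nu\|_\infty\le\delta_n\sum_{\nu>n}\lambda_\nu\|x_\nu\|_\infty\|y_\nu\|_\infty=o(\delta_n).\]
This contradicts \eqref{E:far}.
\end{proof}

Let ${\bf 1}_j$ be the indicator of $\Omega\times\{j\}$, and let $h_j={\bf 1}_j/\|{\bf 1}_j\|_\mx$.

\begin{lemma}\label{L:sparse} For any numbers $\tau_n>0$ one can choose $\{c_k\}$, integers $0<j_1<j_2<\dots$ and a nonzero ultra-weakly continuous functional $\rho$ which vanishes on $\ma$ and satisfies
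\[|\rho(T)|\le C\sum_n\tau_n\big(\|Th_{j_n}\|+\|Th_{-j_n}\|\big),\qquad T\in\ml(\mx).\]
\end{lemma}

\begin{proof} Choose $j_n$ so that $e^{-j_n}\le\tau_n$ and the numbers $z_n=2\cosh j_n$ satisfy $z_{n+1}\ge4z_n^2$. Let $B_M(z)=\prod_{n\le M}(1-z/z_n)$. For $0\le k\le M-2$ the sum of the residues of $z^k/B_M(z)$ is zero, that is,
\[\sum_{n\le M}z_n^k/B_M'(z_n)=0.\]
We have $z_n/z_i-1\ge\sqrt{z_n}$ for $i<n$, and $\prod_{i>n}(1-z_n/z_i)\ge1/2$. Hence $|1/B_M'(z_n)|\le2z_n^{(3-n)/2}$, and the limits $\mu_n=\lim_M1/B_M'(z_n)$ exist and are nonzero. By dominated convergence $\sum_n\mu_nz_n^k=0$ for all $k\ge0$. Since $\cosh lt$ is a polynomial in $\cosh t$, we get
\begin{equation}\label{E:moments}
\sum_n\mu_n\big(e^{lj_n}+e^{-lj_n}\big)=0\quad\text{for all }l\in\mathbb{Z}.
\end{equation}

Put $c_k=2^{-k}/j_{2^{k+3}}$, so that $\sum c_k\le1$. Separating the terms with $2^{k+3}<n$, we obtain
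\[\gamma(j_n)\le j_n\sum_k\min(c_kj_n,2^k)\le(n/4+1)j_n.\]
By \eqref{E:diff}, $\|{\bf 1}_j\|_\mx\|{\bf 1}_{-j}\|_{\mx^*}\le e^{\gamma(j)}$. Also, since $z_n\ge e^{j_n}$,
\[|\mu_n|e^{\gamma(j_n)}\le2e^{(5/2-n/4)j_n}\le2e^{-j_n}\quad\text{for }n\ge14.\]
Therefore the functional
\[\rho(T)=\sum_n\mu_n\big(\langle T{\bf 1}_{j_n},{\bf 1}_{-j_n}\rangle+\langle T{\bf 1}_{-j_n},{\bf 1}_{j_n}\rangle\big)\]
is ultra-weakly continuous and satisfies the required estimate. Its value on the operator of multiplication by ${\bf 1}_{j_1}$ is $\mu_1\ne0$. By \eqref{E:pair} it vanishes on bounded monomials with $m\ne0$, and by \eqref{E:moments} it vanishes on those with $m=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:widths}] Choose an orthonormal system $\{v_{\pm n}\}_{n\ge1}$ in $\lin(K)$ whose orthogonal complement is infinite-dimensional. There are $A_n>0$ such that $\|Tv_{\pm n}\|\le A_n\|T\|_K$ for all $T$. Apply Lemma \ref{L:sparse} with $p=2$ and $\tau_n=2^{-n}/A_n$. The system $\{h_{\pm j_n}\}$ is orthonormal and has infinite-dimensional orthogonal complement. So we can identify $\mx$ with $\mh$ by a unitary operator which takes $h_{\pm j_n}$ to $v_{\pm n}$. Let $\mb$ be the ultra-weak closure of $\ma$. The nonzero functional $\rho$ vanishes on $\mb$ and satisfies $|\rho(T)|\le2C\|T\|_K$. This proves {\bf (B)}.

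To prove {\bf (A)}, take $\delta_n$ from Lemma \ref{L:delta} and put $\ep_n=2^{-n}\delta_{(n+1)^2}$. If $d_n(K')=O(\ep_n)$, there are $n$-dimensional subspaces $V_n$ such that $\dist(x,V_n)\le C'\ep_n$ for all $x\in K'$. Choose an orthonormal sequence $\{f_\nu\}$ with $V_n\subset\lin\{f_1,\dots,f_{n^2}\}$ for all $n$. Its closed span contains $K'$. Let $t_\nu$ be the maximum over $x\in K'$ of the modulus of the $\nu$-th Fourier coefficient of $x$. Then $t_\nu\le C'\ep_n$ for $n^2<\nu\le(n+1)^2$, whence
\[\sum_\nu t_\nu/\delta_\nu<\infty,\qquad\|T\|_{K'}\le\sum_\nu t_\nu\|Tf_\nu\|.\]

Let $\sigma$ be a linear functional which vanishes on $\ma$ and satisfies $|\sigma(T)|\le\|T\|_{K'}$. By the Hahn--Banach theorem in $\ell_1(\mh)$, it has the form $\sigma(T)=\sum_\nu\langle Tf_\nu,g_\nu\rangle$ with $\|g_\nu\|\le t_\nu$. Lemma \ref{L:delta} gives $\sigma=0$. So $\ma$ is dense on $K'$.
\end{proof}

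From Corollary \ref{C:trans} and Lemma \ref{L:sparse} we also get

\begin{corollary} For $1\le p<\infty$ the algebra $\ml(L_p[0,1])$ has a proper unital ultra-weakly closed subalgebra which is \WOT-dense.
\end{corollary}

\begin{remark} {\rm The numbers $\ep_n$ come from a compactness argument, and we have no estimate for them in terms of $d_n(K)$. We do not know whether they can be made to decay arbitrarily slowly for a suitable proper ultra-weakly closed algebra.}
\end{remark}

\section{Operator ranges and pairs of operators}

In this section $\mh$ is a separable infinite-dimensional Hilbert space. The method of \cite{Arv67,Foi72} reduces density of a transitive algebra to the study of linear maps which commute with it and are defined on invariant operator ranges. The next result shows that in this method one can restrict attention neither to closed operators nor to a bounded number of maps.

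\begin{corollary} For each $n\ge2$ there is a proper \WOT-closed transitive algebra $\mb\subset\ml(\mh)$ with the following properties.
\begin{itemize}
\item[{\bf (i)}] Every closable operator which has a dense $\mb$-invariant domain and commutes with $\mb$ is scalar.
\item[{\bf (ii)}] There are a dense $\mb$-invariant operator range $\my$ and linear maps $S_1,\dots,S_n:\my\to\mh$ commuting with $\mb$ whose joint graph $\{(y,S_1y,\dots,S_ny):y\in\my\}$ is closed in $\mh^{n+1}$, while the joint graph of any $n-1$ of them is dense in $\mh^n$.
\end{itemize}
\end{corollary}

\begin{proof} Let $\mb$ be the algebra from Theorem \ref{T:main}.

{\bf (i)} Let $S$ be such an operator. If $x$ and $Sx$ were linearly independent, then by $2$-transitivity the graph of $S$ would be dense in $\mh^2$. So every nonzero vector in the domain is an eigenvector, and $S$ is scalar.

{\bf (ii)} Let $\sum_{\nu=0}^n\langle Tf_\nu,g_\nu\rangle$ be a functional of rank $n+1$ vanishing on $\mb$, and let $M$ be the closure of $\{(Tf_0,\dots,Tf_n):T\in\mb\}$. For each $(x_\nu)\in M$ the functional $\sum_\nu\langle Tx_\nu,g_\nu\rangle$ vanishes on $\mb$. If $x_0=0$, its rank is at most $n$, so it is zero. Since the $g_\nu$ are linearly independent, all $x_\nu$ are then zero. Thus $M$ is the joint graph of $n$ maps commuting with $\mb$. Their domain $\my$ is the image of $M$ under a coordinate projection, so it is an operator range. The density statements follow from the $n$-transitivity of $\mb$ and the linear independence of the $f_\nu$.
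\end{proof}

An algebra with one generator is commutative, so it cannot be $2$-transitive. Two generators are already enough to separate all the conditions in \eqref{E:chain}.

\begin{corollary} For each $n$ there are operators $A=A^*$ and $B$ on $\mh$ such that the unital algebra generated by them is $n$-transitive but not $(n+1)$-transitive. There is also such a pair for which this algebra is \WOT-dense but not ultra-weakly dense.
\end{corollary}

\begin{proof} Let $\mb$ be an algebra from Theorem \ref{T:main} or Theorem \ref{T:widths}, and let $\{T_k\}$ be a strongly dense sequence in its unit ball. Denote by $E_{ij}$ the matrix units on $\ell_2$. On $\mh\otimes\ell_2$ put
\[A=\sum_kk^{-1}I\otimes E_{kk},\qquad B=\sum_k2^{-k}\big(T_k\otimes E_{kk}+I\otimes E_{k,k+1}+I\otimes E_{k+1,k}\big).\]
Let $\mb_1$ be the unital algebra generated by $A$ and $B$. All matrix entries of its elements belong to $\mb$. So each functional vanishing on $\mb$, applied to the first diagonal entry, gives a functional of the same rank vanishing on $\mb_1$.

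Conversely, the norm closure of $\mb_1$ contains the spectral projections $I\otimes E_{kk}$ of $A$, hence all $I\otimes E_{ij}$ and all $T_k\otimes E_{ij}$. Let a nonzero ultra-weakly continuous functional $\rho$ vanish on $\mb_1$. Then all functionals $T\mapsto\rho(T\otimes E_{ij})$ vanish on $\mb$. At least one of them is nonzero, and its rank does not exceed that of $\rho$. Thus $\mb_1$ and $\mb$ satisfy the same conditions from \eqref{E:chain}.
\end{proof}

\end{document}
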